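\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Lieb--Solovej inequality\\ for every irreducible representation of $SU(N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lieb and Solovej proved that, in the symmetric representations of $SU(N)$, coherent states maximize the integral of every convex function of the Husimi function. They conjectured that this extends to other representations and groups. We prove it for all irreducible representations of $SU(N)$. We also prove it for every compact simple Lie group when the highest weight is K\"ahler--Einstein, which includes all multiples of fundamental weights. Coherent states are the only maximizers unless the function is affine. Sharp Faber--Krahn, $L^p$--$L^q$ and Remez inequalities on flag manifolds follow. The main new tool is a sharp bound for the average of the logarithmic derivative of a holomorphic section over a level set of its norm. For $SU(N)$ we prove it by iterating H\"ormander's $L^2$ method along the weight lattice.
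\end{abstract}

\section{Introduction}

Let $G$ be a compact connected semisimple Lie group with Haar probability measure $dg$, and write $|\Omega|$ for the measure of a set. Let $V$ be an irreducible unitary representation with $\dim V>1$, highest weight $\lambda$ and unit highest weight vector $v$. The nonzero multiples of the vectors $gv$, and the projections onto them, are called \emph{coherent}. The \emph{Husimi functions} of a density operator $\sigma$ and of a vector $\psi$ are
\[
Q_\sigma(g)=\ip{gv}{\sigma gv},\qquad u_\psi(g)=|\ip{\psi}{gv}|^2 .
\]

Aniello \cite{An} introduced a group-covariant product of quantum states, the twirled product, and asked how general entropies behave under it. With a coherent fiducial state, the product is
\[
\sigma\odot\sigma'=\int_G g\sigma'g^{-1}\,d\nu_\sigma(g),\qquad d\nu_\sigma=(\dim V)\,Q_\sigma\,dg .
\]
Both partial maps are unital channels, so the product is majorized by each factor. The sharp question is how little randomness a quantum state can inject, that is, how concentrated $\nu_\sigma$ can be. The expected answer, for all entropies at once, is
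\begin{equation}\label{LS}
\int_G\Phi(Q_\sigma)\,dg\le\int_G\Phi(u_v)\,dg\qquad\text{for every continuous convex }\Phi:[0,1]\to\R .
\end{equation}
This is the generalized Wehrl conjecture of Lieb and Solovej \cite{LS14,LS16}.

\subsection*{Previous results}

The problem goes back to Wehrl \cite{We} and Lieb \cite{Li}, who treated the entropy for the Heisenberg group. For compact groups the best known results are the following.
\begin{itemize}
\item Lieb and Solovej proved \eqref{LS} for $SU(2)$ \cite{LS14} and for the symmetric representations of $SU(N)$ \cite{LS16}. The cases of equality were determined in \cite{Fr,KNOT,NRT}.
\item For arbitrary $G$ and $\lambda$, Sugita \cite{Su} proved \eqref{LS} for integer powers. Zhang \cite{Zh} recently proved it for $\Phi(s)=s\log s$, for $s^p$ with $p>1$, and for $-s^p$ with $0<p<1$.
\end{itemize}
For noncompact groups see \cite{NT,Ku,GR}.

To my knowledge, for compact simple $G$ the full inequality \eqref{LS} had been proved only when the coherent states form a projective space. The case of non-symmetric representations of $SU(N)$ is recorded as open in \cite{St}. The proof of Lieb and Solovej rests on a majorization theorem for the so-called Cartan channels. Reuvers \cite{Re} has shown that this channel theorem fails for general representations, already for $SU(3)$.

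\subsection*{New results}

Let $\rho$ be half the sum of the positive roots. Call $\lambda\neq0$ \emph{K\"ahler--Einstein} if
\begin{equation}\label{KE}
\sum_{\alpha>0,\ (\lambda,\alpha)>0}\alpha=\kappa\lambda\qquad\text{for some }\kappa>0 .
\end{equation}
Multiples of $\rho$ have this property. So does every multiple of a fundamental weight, because the left side is fixed by each simple reflection that fixes $\lambda$. We assume:
\begin{quote}
\textbf{(H)} For each simple factor of $G$, either the factor is of type $A$, or the corresponding component of $\lambda$ is zero or K\"ahler--Einstein.
\end{quote}
In particular, \emph{every irreducible representation of $SU(N)$ satisfies} (H). So do the fundamental and adjoint representations of all compact simple groups, and all their Cartan powers.

\begin{theorem}\label{main}
Assume {\rm(H)}. Then \eqref{LS} holds for every density operator $\sigma$ on $V$. If $\Phi$ is not affine, equality holds if and only if $\sigma$ is a coherent projection.
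\end{theorem}

For vectors, the Hilbert norm can be replaced by any other $L^p$ normalization.

\begin{theorem}\label{mainp}
Assume {\rm(H)}. Let $p>0$ and let $\psi\in V$ satisfy $\int u_\psi^p=\int u_v^p$. Then $u_\psi\le1$, and
\[
\int_G\Phi(u_\psi^p)\,dg\le\int_G\Phi(u_v^p)\,dg
\]
for every continuous convex $\Phi$ on $[0,1]$. If $\Phi$ is not affine, equality holds if and only if $\psi$ is coherent.
\end{theorem}

The right sides are explicit. Put $d(p)=\prod_{\alpha>0}(p\lambda+\rho,\alpha)/(\rho,\alpha)$. For positive integers $p$, Schur orthogonality and Weyl's dimension formula give $\int u_v^p=1/d(p)$. These moments determine the law of $u_v$. It is the law of $\prod_{\alpha>0}U_\alpha^{(\lambda,\alpha)/(\rho,\alpha)}$, where the $U_\alpha$ are independent and uniform on $[0,1]$. Hence $\int u_v^p=1/d(p)$ for all $p>0$.

\begin{corollary}\label{cor}
Assume {\rm(H)}. Let $\sigma$ be a density operator and $\psi\ne0$ a vector.
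\begin{enumerate}
\item[(a)] (Faber--Krahn.) If $0<t<1$ and $|\Omega|=|\{u_v>t\}|$, then $\int_\Omega Q_\sigma\le\int_{\{u_v>t\}}u_v$. Equality holds if and only if $\sigma$ is coherent and $\Omega=\{Q_\sigma>t\}$ up to a null set.
\item[(b)] (Contractivity.) If $0<p<q$, then $\big(d(q)\int u_\psi^q\big)^{1/q}\le\big(d(p)\int u_\psi^p\big)^{1/p}$, with equality only for coherent $\psi$.
\item[(c)] (Remez.) If $0<t<1$, then $|\{u_\psi<t\max u_\psi\}|\le|\{u_v<t\}|$.
\end{enumerate}
\end{corollary}

Part (a) gives the exact optimal concentration of the twirling measures $\nu_\sigma$. The proof also yields a monotonicity principle of independent interest. It is a flag-manifold analogue of the inequality of Fefferman, Jodeit and Perlman \cite{FJP} for symmetric convex sets.

\begin{theorem}\label{contr}
Let $V$ be any irreducible representation of $U(n)$, extended holomorphically to $GL_n(\C)$. If $A\in GL_n(\C)$ acts on $V$ with norm at most $1$, then
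\[
|\{u_{A\psi}>t\}|\le|\{u_\psi>t\}|\qquad\text{for all }\psi\in V,\ t>0 .
\]
\end{theorem}

I do not settle \eqref{LS} for simple groups outside type $A$ when $\lambda$ fails \eqref{KE}. For those weights, the only missing ingredient is inequality \eqref{B} below.

\subsection*{Method}

As in Zhang's paper \cite{Zh}, whose strategy is related to \cite{FL}, we sum the second variations at a maximizer over the directions of the Lie algebra. For power functions the first variation cancels the cross term in this sum. For general $\Phi$ it does not. The cross term is the average of a vector-valued function $h$ over a level set of $u_\psi$. Pointwise, $h$ is unbounded and $|h|\ge|\lambda|$. The new fact is that its average over every level set has norm at most $|\lambda|$.

Section~\ref{sec:var} shows that this bound implies Theorems~\ref{main} and~\ref{mainp}. Section~\ref{sec:A} proves the bound in type $A$, using H\"ormander's duality argument \cite{Ho} and a Casimir identity in the spirit of Kostant \cite{Ko}. Section~\ref{sec:KE} proves it for K\"ahler--Einstein weights, using a convexity argument of Berndtsson \cite{Be}.

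\section{Notation and the barycentre bound}\label{sec:not}

In this section $G$ is any compact connected Lie group, with maximal torus $T$. Inner products are linear in the second argument.

Let $X\mapsto X^*$ be the antilinear map of $\g_\C$ that equals $-1$ on $\g$. Fix an invariant symmetric bilinear form $(\cdot,\cdot)$ on $\g_\C$ that is positive definite on $i\g$, and put $|X|^2=(X,X^*)$. We regard weights as elements of $i\mathfrak t$. For each positive root $\alpha$ choose a root vector $E_\alpha$ such that $F_\alpha=E_\alpha^*$ satisfies $(E_\alpha,F_\alpha)=1$. Then $[E_\alpha,F_\alpha]=\alpha$. Let $(H_j)$ be an orthonormal basis of $i\g$.

For $X\in\g$ and a function $s$ on $G$ write
\[
Xs(g)=\tfrac{d}{dt}\big|_{0}\,s(ge^{tX}),\qquad L_Xs(g)=\tfrac{d}{dt}\big|_{0}\,s(e^{tX}g),
\]
and extend both complex-linearly in $X$. The operators $X$ and $L_Y$ commute. We have $\overline{Xs}=-X^*\bar s$, and likewise for $L_X$. The formal adjoint of $E_\alpha$ on $L^2(G)$ is $F_\alpha$.

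Given $\psi\ne0$, put $f(g)=\ip{\psi}{gv}$, $u=|f|^2$ and $\ell=\log u$. The function $f$ is real analytic and nonzero, and $E_\alpha f=0$. On $\{f\ne0\}$ define
\[
\xi_\alpha=\frac{F_\alpha f}{f},\qquad h_X=\frac{L_Xf}{f}=\frac{\ip{\psi}{Xgv}}{\ip{\psi}{gv}} .
\]
Direct differentiation gives
\begin{equation}\label{basic}
F_\alpha\ell=\xi_\alpha,\quad E_\alpha\ell=-\overline{\xi_\alpha},\quad E_\alpha\xi_\alpha=(\lambda,\alpha),\quad E_\alpha h_X=0,\quad L_X\ell=h_X-\overline{h_{X^*}} .
\end{equation}
At the point $g$, the operator $L_X$ is the right derivative along $\Ad_{g^{-1}}X$. Hence $h_X=(h,X)$, where
\begin{equation}\label{h}
h(g)=\Ad_g\Big(\lambda+\sum_{\alpha>0}\xi_\alpha(g)E_\alpha\Big),\qquad |h|^2=|\lambda|^2+|\xi|^2,\quad |\xi|^2=\sum_{\alpha>0}|\xi_\alpha|^2 .
\end{equation}

A \emph{cutoff} is a smooth real function on $\R$ that vanishes near $-\infty$. If $a$ is a cutoff, then $a(\ell)$ vanishes near the zeros of $f$. Its product with any smooth function on $\{f\neq0\}$ is therefore smooth on $G$.

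\begin{lemma}\label{ids}
For every cutoff $a$ and every $X\in\g_\C$,
\begin{align}
\int a(\ell)\,h&\in i\g,\label{I0}\\
\int a'(\ell)\,|\xi|^2&=2(\lambda,\rho)\int a(\ell),\label{I1}\\
\int a'(\ell)\big(|h_X|^2-|h_{X^*}|^2\big)&=\int a(\ell)\,h_{[X,X^*]} .\label{I2}
\end{align}
\end{lemma}

\begin{proof}
Use \eqref{basic} throughout. For \eqref{I0}, expand $\int L_X\big(A(\ell)\big)=0$, where $A'=a$. For \eqref{I1}, expand $\sum_\alpha\int E_\alpha\big(a(\ell)\xi_\alpha\big)=0$. For \eqref{I2}, multiply the identity $h_{[X,X^*]}=L_{X^*}h_X-L_Xh_{X^*}$ by $a(\ell)$ and integrate by parts.
\end{proof}

We say that $V$ satisfies the \emph{barycentre bound} if
\begin{equation}\label{B}
\Big|\int\theta(\ell)\,h\Big|\le|\lambda|\int\theta(\ell)\qquad\text{for all }\psi\ne0\text{ and all }0\le\theta\in C_c^\infty(\R).\tag{B}
\end{equation}
Rescaling $\psi$ shifts $\ell$ by a constant and does not change $h$.

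We need two variation formulas. For $H\in i\g$ let $\psi_r=e^{rH/2}\psi$ and $\ell_r=\log u_{\psi_r}$. Let $\Psi$ be smooth and constant near $-\infty$, and let $n$ be a real $C^2$ function with $n(0)=0$. Then, at $r=0$,
\begin{equation}\label{var}
\begin{aligned}
\frac{d}{dr}\int\Psi(\ell_r-n(r))&=\int\Psi'(\ell)\,(h_H-n'(0)),\\
\frac{d^2}{dr^2}\int\Psi(\ell_r-n(r))&=\int\Psi''(\ell)\,|h_H-n'(0)|^2-n''(0)\int\Psi'(\ell).
\end{aligned}
\end{equation}
To see this, note that $f_\zeta(g)=\ip{\psi}{e^{\zeta H}gv}$ is holomorphic in $\zeta\in\C$. By invariance of Haar measure, $\int\Psi\big(\log|f_\zeta|^2-n(\zeta+\bar\zeta)\big)$ depends only on $r=\zeta+\bar\zeta$. Applying $\partial_\zeta$ and $\partial_\zeta\partial_{\bar\zeta}$ gives \eqref{var}.

\section{The barycentre bound implies Theorems \ref{main} and \ref{mainp}}\label{sec:var}

Fix $p>0$ and put
\[
I(\psi)=\int u^p,\qquad m(\psi)=\frac{1}{I(\psi)}\int u^p\,h,\qquad n_H(r)=\frac1p\log\frac{I(e^{rH/2}\psi)}{I(\psi)} .
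\]

\begin{lemma}\label{mom}
The map $m:V\setminus\{0\}\to i\g$ is well defined and continuous. Each $n_H$ is convex and $C^2$, with
\begin{equation}\label{n}
n_H'(0)=(m,H),\qquad \sum_jn_{H_j}''(0)=p\big(|\lambda|^2-|m|^2\big)+2(\lambda,\rho).
\end{equation}
Moreover $|m(\psi)|\le|\lambda|$, with equality only if $\psi$ is coherent.
\end{lemma}

\begin{proof}
Choose $\theta\in C_c^\infty(\R)$ with $e^{px}=\int_\R\theta(x-\tau)e^{p\tau}d\tau$. For any $0\le\theta_1\in C_c^\infty(\R)$, \eqref{h} and \eqref{I1} give
\[
\int\theta_1(\ell-\tau)\,|h|^2\le|\lambda|^2\|\theta_1\|_\infty+2(\lambda,\rho)\|\theta_1\|_{L^1(\R)}
\]
for all $\tau$ and $\psi$. The left side vanishes for large $\tau$, locally uniformly in $\psi$. Take $\theta_1\ge|\theta|+|\theta'|+|\theta''|$. Dominated convergence in $\tau$ then shows that $m$ is well defined and continuous, and that $n_H$ is $C^2$. It also shows that \eqref{I0}, \eqref{I1} and \eqref{var} hold for the function $e^{px}$. Therefore
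\[
n_H'(0)=(m,H),\qquad n_H''(0)=\frac pI\int u^p\,|h_H-(m,H)|^2,\qquad p\int u^p|\xi|^2=2(\lambda,\rho)I .
\]
This proves \eqref{n}. Applied to $\psi_r$, it proves convexity.

Replacing $\psi$ by $g\psi$ replaces $m$ by $\Ad_gm$, so we may assume that $m$ is dominant. If $H$ is dominant, its largest eigenvalue on $V$ is $(\lambda,H)$. Hence $n_H(r)\le r(\lambda,H)+\text{const}$ for $r\ge0$, and convexity gives $n_H'\le(\lambda,H)$ everywhere. Taking $H=m$ yields $|m|^2\le(\lambda,m)$. Thus $|m|\le|\lambda|$, and equality forces $m=\lambda$.

If $m=\lambda$, take $H$ dominant and regular. Then $n_H'$ is constant on $[0,\infty)$, so $n_H''(0)=0$ and $h_H\equiv(\lambda,H)$. This says that $H\psi=(\lambda,H)\psi$, so $\psi\in\C v$.
\end{proof}

Let $\Sigma=\{\psi:I(\psi)=I(v)\}$, which is compact. For $t>0$ put $J_t(\psi)=\int(u_\psi^p-t)_+$.

\begin{proposition}\label{maxi}
Assume \eqref{B}. If $\psi_0$ maximizes $J_t$ on $\Sigma$ and $J_t(\psi_0)>0$, then $\psi_0$ is coherent.
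\end{proposition}

\begin{proof}
Let $\Phi_\eps$ be smooth and convex, equal to $0$ on $(-\infty,t]$, and with slope $1$ on $[t+\eps,\infty)$. Put $\Psi(x)=\Phi_\eps(e^{px})$. Then
\[
\theta_\eps(x):=\Psi''(x)-p\Psi'(x)=p^2e^{2px}\Phi_\eps''(e^{px})
\]
is nonnegative and compactly supported.

Let $\psi_\eps$ maximize $\int\Phi_\eps(u_\psi^p)-\|\psi-\psi_0\|^4$ over $\Sigma$. Since $\Phi_\eps(s)\to(s-t)_+$ uniformly, $\psi_\eps\to\psi_0$ as $\eps\to0$. Below, $\ell$, $h$, $\xi$, $m$ and $n_H$ refer to $\psi_\eps$.

The curves $\gamma_j(r)=e^{-n_{H_j}(r)/2}e^{rH_j/2}\psi_\eps$ lie in $\Sigma$. Put $\phi_j(r)=\int\Phi_\eps(u^p_{\gamma_j(r)})$. By Lemma~\ref{mom}, $\gamma_j'(0)$ and $\gamma_j''(0)$ are bounded uniformly in $\eps$. So the first two derivatives of $\|\gamma_j(r)-\psi_0\|^4$ at $r=0$ tend to zero. Maximality and \eqref{var} give
\[
\Gamma:=\sum_j\phi_j'(0)H_j=\int\Psi'(\ell)(h-m)\to0,\qquad \sum_j\phi_j''(0)\le o(1).
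\]

Put $R=|\lambda|^2-2(m,h)+|m|^2$. By \eqref{var}, \eqref{h}, \eqref{I0} and \eqref{n},
\[
\sum_j\phi_j''(0)=\int\Psi''(\ell)\big(R+|\xi|^2\big)-\Big(p(|\lambda|^2-|m|^2)+2(\lambda,\rho)\Big)\int\Psi'(\ell).
\]
The terms containing $|\xi|^2$ and $(\lambda,\rho)$ cancel, by \eqref{I1}. Also
\[
(|\lambda|^2-|m|^2)\int\Psi'(\ell)=\int\Psi'(\ell)R+2(m,\Gamma).
\]
Hence $\sum_j\phi_j''(0)=\int\theta_\eps(\ell)R-2p(m,\Gamma)$. Now \eqref{B} gives
\begin{equation}\label{squeeze}
(|\lambda|-|m|)^2\int\theta_\eps(\ell)\le\int\theta_\eps(\ell)R\le o(1).
\end{equation}

It remains to bound $\int\theta_\eps(\ell)$ from below. Apply \eqref{I1} to $a(x)=\Phi_\eps'(e^{px})$, which satisfies $0\le a'\le\theta_\eps/(pt)$. On $\{u^p\ge t\}$ we have $|\xi|^2\le C$, with $C$ uniform over $\Sigma$. Thus
\[
\frac{C}{pt}\int\theta_\eps(\ell)\ge2(\lambda,\rho)\int\Phi_\eps'(u_{\psi_\eps}^p).
\]
By Fatou's lemma, the lower limit of the right side is at least $2(\lambda,\rho)\,|\{u_{\psi_0}^p>t\}|>0$. So \eqref{squeeze} gives $|m(\psi_0)|=|\lambda|$, and $\psi_0$ is coherent by Lemma~\ref{mom}.
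\end{proof}

\begin{proof}[Proof of Theorem \ref{mainp}, assuming \eqref{B}]
Coherent vectors in $\Sigma$ have norm one, so $J_1$ vanishes on them. By Proposition~\ref{maxi}, $J_1$ vanishes on all of $\Sigma$. That is, $u_\psi\le1$.

For $0<t<1$ we have $J_t(v)>0$. The proposition then gives $J_t(\psi)<J_t(v)$ for every non-coherent $\psi\in\Sigma$. A continuous convex function on $[0,1]$ has the representation
\[
\Phi(s)=(1-s)\Phi(0)+s\Phi(1)+\int_{(0,1)}\big((s-t)_+-(1-t)s\big)\,\Phi''(dt),
\]
in which the integrand is nonpositive. Since $I(\psi)=I(v)$, Tonelli's theorem gives
\begin{equation}\label{rep}
\int\Phi(u_v^p)-\int\Phi(u_\psi^p)=\int_{(0,1)}\big(J_t(v)-J_t(\psi)\big)\,\Phi''(dt).
\end{equation}
This proves the inequality and the statement about equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming \eqref{B}]
Take $p=1$, so that $\Sigma$ is the unit sphere. Put $J_t(\sigma)=\int(Q_\sigma-t)_+$. By convexity in $\sigma$, we have $J_t(\sigma)\le J_t(v)$. Formula \eqref{rep} also holds with $Q_\sigma$ in place of $u_\psi$. So it suffices to show that $J_t(\sigma)<J_t(v)$ when $0<t<1$ and $\sigma$ has rank at least two.

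This is clear if $Q_\sigma\le t$ everywhere. Otherwise choose $g$ with $Q_\sigma(g)>t$, and a unit vector $\varphi$ in the range of $\sigma$ orthogonal to $gv$. Write $\sigma=\delta|\varphi\rangle\langle\varphi|+(1-\delta)\sigma'$, with $0<\delta<1$ and $\sigma'$ a density operator. Near $g$ we have $u_\varphi<t<Q_{\sigma'}$. Hence
\[
J_t(\sigma)<\delta J_t(\varphi)+(1-\delta)J_t(\sigma')\le J_t(v).\qedhere
\]
\end{proof}

\section{The barycentre bound for $U(n)$}\label{sec:A}

Let $G=U(n)$ with $(X,Y)=\tr XY$, and let $\lambda=(\lambda_1\ge\dots\ge\lambda_n)$ be arbitrary. The simple roots are $\alpha_i=e_i-e_{i+1}$. Fix $\psi\ne0$ and $1\le r<n$, and put
\[
\mu=e_1+\dots+e_r,\qquad C(\chi)=\tfrac12(\chi,\chi+2\rho).
\]
For $\chi\in\mathbb Z^n$, write $\chi\le\mu$ if $\mu-\chi=\sum_ik_i\alpha_i$ with integers $k_i\ge0$. In that case set
\[
S(\chi)=\{i:k_i>0\},\qquad c_\chi=C(\mu)-C(\chi),\qquad d_\chi=(\lambda,\mu-\chi)\ge0 .
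\]

For $S\subset\{1,\dots,n-1\}$, let $R_S$ be the set of positive roots spanned by $\{\alpha_i:i\in S\}$. Let $G_S\supset T$ be the block-diagonal subgroup with positive roots $R_S$. Each coset $gG_S$ carries its invariant probability measure. A function $s$ on such a coset has \emph{weight} $\chi$ if $s(xt)=t^\chi s(x)$ for all $t\in T$. For $\alpha\in R_S$, the operator $E_\alpha$ sends weight $\chi$ to weight $\chi+\alpha$.

Let $\mathcal K$ be the class of smooth nonincreasing functions $K:\R\to[0,\infty)$ that are constant near $-\infty$.

\begin{proposition}[Weighted spectral gap]\label{gap}
Let $\chi\le\mu$, $S=S(\chi)$ and $M=gG_S$. For every $K\in\mathcal K$ and every smooth function $s$ of weight $\chi$ on $M$,
\begin{equation}\label{G}
\int_MK(\ell)\sum_{\alpha\in R_S}|E_\alpha s|^2\ \ge\ \int_M\big(c_\chi K(\ell)+d_\chi K'(\ell)\big)|s|^2 .
\end{equation}
\end{proposition}

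The proof uses a Bochner identity. Let $W$ be a cutoff and $w=W(\ell)$. Let $\|\cdot\|_w$ and $\ip{\cdot}{\cdot}_w$ refer to $L^2(M,e^{-w})$. Put
\[
\Xi_S=\sum_{\alpha\in R_S}\xi_\alpha E_\alpha,\qquad D=\sum_{\alpha\in R_S}F_\alpha E_\alpha,\qquad
D_w=\sum_{\alpha\in R_S}e^{w}F_\alpha e^{-w}E_\alpha=D-W'(\ell)\,\Xi_S .
\]
Then $\ip{y}{D_wz}_w=\sum_{\alpha\in R_S}\ip{E_\alpha y}{E_\alpha z}_w$.

\begin{lemma}\label{boch}
If $z$ is smooth of weight $\chi$ on $M$, then
\begin{multline}\label{Boch}
\|D_wz\|_w^2=\sum_{\alpha,\beta\in R_S}\|E_\alpha E_\beta z\|_w^2+\int_MW''(\ell)\,|\Xi_Sz|^2e^{-w}\\
+\sum_{\beta\in R_S}\int_M\Big(C(\chi+\beta)-C(\chi)-(\lambda,\beta)W'(\ell)\Big)|E_\beta z|^2e^{-w}.
\end{multline}
\end{lemma}

\begin{proof}
Fix $\beta\in R_S$, and let $\rho_S$ be half the sum of $R_S$. The Casimir operator of $G_S$ commutes with $E_\beta$. On functions of weight $\chi$ it equals $2D+(\chi,\chi+2\rho_S)$. Since $(\rho_S,\beta)=(\rho,\beta)$, it follows that
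\[
E_\beta Dz=\big(D+C(\chi+\beta)-C(\chi)\big)E_\beta z .
\]

Let $\Xi=\sum_{\alpha>0}\xi_\alpha E_\alpha$. By \eqref{h}, we have the identity of differential operators
\begin{equation}\label{Z}
\lambda+\Xi=\sum_jh_{H_j}L_{H_j}\qquad\text{on }\{f\ne0\},
\end{equation}
where $\lambda\in i\mathfrak t$ acts as a right derivative. The right side commutes with $E_\beta$, by \eqref{basic}. Therefore $[E_\beta,\Xi]=[\lambda,E_\beta]=(\lambda,\beta)E_\beta$. Now $[E_\beta,\Xi_S]$ involves only the $E_\alpha$ with $\alpha\in R_S$, while $[E_\beta,\Xi-\Xi_S]$ involves only the others. Hence $[E_\beta,\Xi_S]=(\lambda,\beta)E_\beta$.

Combining these facts with $E_\beta\ell=-\overline{\xi_\beta}$, we get
\[
E_\beta D_wz=\Big(D_w+C(\chi+\beta)-C(\chi)-(\lambda,\beta)W'(\ell)\Big)E_\beta z+W''(\ell)\,\overline{\xi_\beta}\;\Xi_Sz .
\]
Pair this with $E_\beta z$ in $L^2(M,e^{-w})$ and sum over $\beta$.
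\end{proof}

\begin{proof}[Proof of Proposition \ref{gap}]
We use induction on the height $\sum_ik_i$ of $\mu-\chi$. If $c_\chi\le0$, the right side of \eqref{G} is nonpositive and there is nothing to prove. This covers $\chi=\mu$.

Assume that $c:=c_\chi>0$. Fix $d>d_\chi$ and put $\kappa=c/d$. Let $\eta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[\eps,\infty)$. Let $W$ be the cutoff with $W'=\kappa(1-\eta)$. Then
\begin{equation}\label{eta}
c-dW'=c\eta,\qquad W''=\kappa|\eta'|,\qquad e^{-W}\in\mathcal K .
\end{equation}
In the integrals below these functions are evaluated at $\ell$, and all sums run over $R_S$.

\smallskip
\emph{Step 1: an a priori estimate.} Each $\beta\in R_S$ is a sum of \emph{distinct} simple roots $\alpha_i$ with $i\in S$. Hence $\chi+\beta\le\mu$ and $S(\chi+\beta)\subset S$.

Let $z$ be smooth of weight $\chi$ on $M$. Apply the induction hypothesis to $E_\beta z$ with $K=e^{-W}$, and average over the cosets of $G_{S(\chi+\beta)}$ in $M$. Adding the omitted nonnegative terms on the left gives
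\[
\sum_\alpha\|E_\alpha E_\beta z\|_w^2\ge\int_M\big(c_{\chi+\beta}-d_{\chi+\beta}W'\big)|E_\beta z|^2e^{-w}.
\]
Insert this in \eqref{Boch}. The constants telescope:
\[
c_{\chi+\beta}+C(\chi+\beta)-C(\chi)=c,\qquad d_{\chi+\beta}+(\lambda,\beta)=d_\chi<d .
\]
Since $W'\ge0$, \eqref{eta} now gives
\begin{equation}\label{apr}
\|D_wz\|_w^2\ge\int_M\Big(c\,\eta\sum_\beta|E_\beta z|^2+\kappa|\eta'|\,|\Xi_Sz|^2\Big)e^{-w}.
\end{equation}

\emph{Step 2: $D_w$ is invertible in weight $\chi$.} The entries of $\chi$ are integers with sum $r$, so $|\chi|^2\ge r=|\mu|^2$. Hence
\[
2(\chi,\mu-\chi)=|\mu|^2-|\chi|^2-|\mu-\chi|^2<0 .
\]
So $(\chi,\alpha_i)<0$ for some $i\in S$. For $z$ of weight $\chi$,
\[
\int_M|E_{\alpha_i}z|^2=\int_M|F_{\alpha_i}z|^2-(\chi,\alpha_i)\int_M|z|^2\ge\int_M|z|^2 .
\]
Thus $D_w$ has trivial kernel. Functions of weight $\chi$ are the sections of a line bundle on the compact manifold $M/T$, and $D_w$ is a self-adjoint elliptic operator on them. It is therefore bijective on smooth functions of weight $\chi$.

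\smallskip
\emph{Step 3: duality.} Given $s$, solve $D_wz=\eta(\ell)s$. Since $E_\alpha(\eta s)=\eta E_\alpha s+|\eta'|\,\overline{\xi_\alpha}\,s$,
\[
\|\eta s\|_w^2=\sum_\alpha\ip{E_\alpha z}{E_\alpha(\eta s)}_w
=\int_M\Big(\eta\sum_\alpha\overline{E_\alpha z}\,E_\alpha s+|\eta'|\;\overline{\Xi_Sz}\;s\Big)e^{-w}.
\]
By the Cauchy--Schwarz inequality and \eqref{apr},
\[
\|\eta s\|_w^2\le\|\eta s\|_w\left(\int_M\Big(\frac{\eta}{c}\sum_\alpha|E_\alpha s|^2+\frac{|\eta'|}{\kappa}|s|^2\Big)e^{-w}\right)^{1/2}.
\]
Rearranging,
\[
\int_M\eta\, e^{-w}\sum_\alpha|E_\alpha s|^2\ge\int_M(c\eta^2+d\eta')\,e^{-w}|s|^2 .
\]
Put $K_\eps=\eta e^{-W}$. By \eqref{eta}, $cK_\eps+dK_\eps'=(c\eta^2+d\eta')e^{-W}$. So \eqref{G} holds for $K_\eps$, with $d$ in place of $d_\chi$. The same proof applies to every translate of $K_\eps$.

\smallskip
\emph{Step 4: general $K$.} Since $\ell$ is bounded above, we may assume that $K$ vanishes near $+\infty$. The inequality is linear in $K$, so it holds for
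\[
x\mapsto\int_\R K_\eps(x-\tau)\,\big(-K'(\tau)\big)\,d\tau=\big(K*(-K_\eps')\big)(x).
\]
Here $-K_\eps'$ is a probability density supported in $[0,\eps]$. These functions therefore converge to $K$ in $C^1$ as $\eps\to0$. Finally let $d\downarrow d_\chi$.
\end{proof}

\begin{theorem}\label{baryA}
Let $0\le\theta\in C_c^\infty(\R)$ with $\int\theta(\ell)>0$. Then $b=\int\theta(\ell)h\big/\!\int\theta(\ell)$ is a Hermitian matrix whose spectrum is majorized by $\lambda$. In particular, \eqref{B} holds for every irreducible representation of $U(n)$ or $SU(n)$.
\end{theorem}

\begin{proof}
By \eqref{I0} and \eqref{h}, $b$ is Hermitian and $\tr b=\sum_i\lambda_i$. Let $\Pi$ be an orthogonal projection of rank $r$. Let $\varphi\in\Lambda^r\C^n$ be the wedge product of an orthonormal basis of its range, so that $\ip{\varphi}{X\varphi}=\tr X\Pi$ for $X\in\g_\C$.

Let $(e_J)$ be the standard basis of $\Lambda^r\C^n$, and put $s_J(g)=\ip{\varphi}{ge_J}$. This function has weight $\chi_J=\sum_{i\in J}e_i\le\mu$. The Casimir operator acts on $\Lambda^r\C^n$ by $2C(\mu)$, so $\sum_{\alpha>0}F_\alpha E_\alpha s_J=c_{\chi_J}s_J$. With $K(x)=\int_x^\infty\theta$, integration by parts gives
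\[
\int_GK(\ell)\sum_{\alpha>0}|E_\alpha s_J|^2=c_{\chi_J}\int_GK(\ell)|s_J|^2-\int_G\theta(\ell)\,\overline{s_J}\;\Xi s_J .
\]
Compare this with \eqref{G}, averaged over the cosets in $G$. We obtain
\[
\int_G\theta(\ell)\,\overline{s_J}\,\big(d_{\chi_J}s_J-\Xi s_J\big)\ge0 .
\]
By \eqref{Z}, $d_{\chi_J}s_J-\Xi s_J=(\lambda,\mu)s_J-\ip{\varphi}{h(g)\,ge_J}$. Sum over $J$. The vectors $ge_J$ form an orthonormal basis, so
\[
\int_G\theta(\ell)\big((\lambda,\mu)-\tr h\Pi\big)\ge0 .
\]
Thus $\tr b\Pi\le\lambda_1+\dots+\lambda_r$ for all $r$ and $\Pi$. This is the asserted majorization, and it implies $|b|\le|\lambda|$.

An irreducible representation of $SU(n)$ extends to $U(n)$. The functions $\ell$ and $h$ are invariant under the centre, and $b$ and $\lambda$ have the same central component. So \eqref{B} passes to $SU(n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{contr}]
By the polar decomposition and invariance of Haar measure, we may assume that $A=e^{H/2}$ with $H$ Hermitian. Let $H^\downarrow$ be the vector of eigenvalues of $H$ in decreasing order. The hypothesis says that $(\lambda,H^\downarrow)\le0$. Every $b$ as in Theorem~\ref{baryA} therefore satisfies $\tr bH\le(\lambda,H^\downarrow)\le0$.

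By \eqref{var}, applied at each point of the curve $x\mapsto e^{xH/2}\psi$, the integral $\int\Psi(\ell_x)$ is nonincreasing in $x$ for every nondecreasing cutoff $\Psi$. Compare $x=0$ with $x=1$, and let $\Psi$ increase to the indicator function of $(\log t,\infty)$.
\end{proof}

\section{The barycentre bound for K\"ahler--Einstein weights}\label{sec:KE}

\begin{theorem}\label{baryKE}
If $G$ is semisimple and $\lambda$ satisfies \eqref{KE}, then \eqref{B} holds.
\end{theorem}

The orbit $Y=G[v]\subset\mathbb P(V)$ is a compact connected complex manifold. Let $\omega=i\partial\bar\partial\log\|x\|^2$ be its Fubini--Study form. The functions $\ell$ and $h_X$ descend to $Y$. On $\{f\ne0\}$, each $h_X$ is holomorphic and $i\partial\bar\partial\ell=-\omega$.

For a smooth positive volume form $\nu$ write $\Ric\nu=-i\partial\bar\partial\log\nu$. We use two standard facts.
\begin{enumerate}
\item[(i)] The Ricci form of the invariant measure on $Y$ is the invariant form attached to the weight on the left side of \eqref{KE} \cite[Ch.~8]{Bes}. Under \eqref{KE} it equals $\kappa\omega$.
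\item[(ii)] If $\Ric\nu>0$, then every smooth function $s$ on $Y$ satisfies
\[
\int|s|^2d\nu-\frac{|\int s\,d\nu|^2}{\nu(Y)}\le\int|\bar\partial s|^2_{\Ric\nu}\,d\nu .
\]
This is the H\"ormander--Kodaira estimate for the anticanonical bundle; see \cite[Ch.~VIII]{De} and \cite{Be}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{baryKE}]
Let $W$ be smooth and convex, with $W=0$ on $(-\infty,0]$ and $W'=\kappa$ on $[\eps,\infty)$. Put
\[
K=e^{-W},\qquad k=-K'=W'K,\qquad \theta=k'+\kappa k=\big(W''+W'(\kappa-W')\big)K .
\]
Then $0\le k\le\kappa K$, and $\theta/\kappa$ is a probability density supported in $[0,\eps]$.

It suffices to prove \eqref{B} for this $\theta$. Indeed, rescaling $\psi$ then gives it for all translates of $\theta$, and hence for $\theta*\theta_0$ whenever $0\le\theta_0\in C_c^\infty(\R)$. Letting $\eps\to0$ gives it for $\theta_0$.

In the integrals below, functions of one variable are evaluated at $\ell$. We may assume that $P:=\int\theta>0$. Then $Z:=\int k>0$, because $k>0$ wherever $\theta>0$. Define elements of $i\g$ by
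\[
b=\frac1P\int\theta\,h,\qquad y=\frac1Z\int k\,h .
\]
After replacing $\psi$ by some $g\psi$, we may assume that $y$ is dominant.

\smallskip
\emph{Step 1: for $q$ holomorphic on $\{f\ne0\}\subset Y$,}
\begin{equation}\label{HB}
\int k'|q|^2\ge-\frac{|\int kq|^2}{\int K}.
\end{equation}
For $0<\delta<1$, the measure $\nu=e^{-\delta W(\ell)}dg$ satisfies
\[
\Ric\nu=(\kappa-\delta W')\,\omega+\delta W''\,i\partial\ell\wedge\bar\partial\ell>0 .
\]
The smooth function $s=W'q$ has $\bar\partial s=W''q\,\bar\partial\ell$, so $|\bar\partial s|_{\Ric\nu}^2\le W''|q|^2/\delta$. Apply (ii), let $\delta\to1$, and use $k'=(W''-W'^2)K$.

\smallskip
\emph{Step 2: $(\lambda-y,y)\ge0$.} Let $H$ be dominant and put $A(r)=\int K\big(\ell_r-r(\lambda,H)\big)$. With $q=h_H-(\lambda,H)$, formula \eqref{var} gives
\[
A'(0)=-\int kq,\qquad A''(0)=-\int k'|q|^2 .
\]
So \eqref{HB} says that $(\log A)''(0)\le0$. Applying this to the vectors $e^{r(H-(\lambda,H))/2}\psi$ shows that $\log A$ is concave. For $r\ge0$ these vectors have norm at most $\|\psi\|$, so $\log A$ is bounded below on $[0,\infty)$. Hence $A'(0)\ge0$, that is, $(y,H)\le(\lambda,H)$. Take $H=y$.

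\smallskip
\emph{Step 3: a nonnegative form.} For $X\in\g_\C$ put
\[
\mathcal H(X)=\int k'|h_X|^2-P\,|(b,X)|^2+\kappa Z\,|(y,X)|^2 .
\]
Let $q=h_X-(b,X)$. Expanding with $k'=\theta-\kappa k$ gives
\[
\int k'|q|^2=\mathcal H(X)-\kappa Z\,|(y-b,X)|^2 .
\]
Also $\int kq=Z\,(y-b,X)$ and $Z\le\kappa\int K$. So \eqref{HB} yields $\mathcal H(X)\ge0$.

\smallskip
\emph{Step 4: its trace.} Sum $\mathcal H$ over the orthonormal basis of $\g_\C$ formed by the $E_\alpha$, the $F_\alpha$ and an orthonormal basis of $i\mathfrak t$. By \eqref{h} and \eqref{I1}, the sum is
\[
(P-\kappa Z)|\lambda|^2+2(\lambda,\rho)Z-P|b|^2+\kappa Z|y|^2=P\big(|\lambda|^2-|b|^2\big)+\kappa Z|y|^2 .
\]
Here we used $\kappa|\lambda|^2=2(\lambda,\rho)$, which follows from \eqref{KE}. Since $\mathcal H\ge0$, the same sum is at least
\[
\sum_{\alpha>0,\ (\lambda,\alpha)>0}\big(\mathcal H(E_\alpha)-\mathcal H(F_\alpha)\big)
=\sum_{\alpha>0,\ (\lambda,\alpha)>0}Z\,(y,\alpha)=\kappa Z\,(y,\lambda).
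\]
The first equality uses \eqref{I2} and $b,y\in i\g$, and the second uses \eqref{KE}. Together with Step 2, this gives
\[
P\big(|\lambda|^2-|b|^2\big)\ge\kappa Z\,(\lambda-y,y)\ge0 .\qedhere
\]
\end{proof}

\section{End of the proofs}

\begin{proof}[Proof of Theorems \ref{main} and \ref{mainp}]
By Section~\ref{sec:var}, it is enough to verify \eqref{B}. Passing to a finite cover, write $G=\prod_iG_i$ with $G_i$ simple and simply connected. Write $V=\bigotimes_iV_i$, with highest weights $\lambda^{(i)}$.

Fix all variables except the $i$-th. Then $f$ is either zero or a function of the same form for $V_i$, and the $i$-th component $h^{(i)}$ of $h$ is the associated function \eqref{h}. Theorem~\ref{baryA} or Theorem~\ref{baryKE}, integrated over the other variables, gives
\[
\Big|\int\theta(\ell)h^{(i)}\Big|\le|\lambda^{(i)}|\int\theta(\ell).
\]
This also holds when $\lambda^{(i)}=0$, since then $h^{(i)}=0$. Squaring and summing over $i$ gives \eqref{B}.
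\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) By Theorem~\ref{main},
\[
\int_\Omega Q_\sigma\le t|\Omega|+\int(Q_\sigma-t)_+\le t|\Omega|+\int(u_v-t)_+=\int_{\{u_v>t\}}u_v .
\]
The second inequality is an equality exactly when $\sigma$ is coherent. In that case $\{Q_\sigma=t\}$ is a null set, so the first is an equality exactly when $\Omega=\{Q_\sigma>t\}$ up to a null set.

(b) Rescale $\psi$ and apply Theorem~\ref{mainp} with $\Phi(s)=s^{q/p}$.

(c) Normalize $\max u_\psi=1$. Then $a_p=(\int u_v^p/\!\int u_\psi^p)^{1/p}\to1$ as $p\to\infty$. Apply Theorem~\ref{mainp} to $a_p^{1/2}\psi$, with $\Phi(s)=(1-s/t^p)_+$. This gives
\[
\int\big(1-(a_pu_\psi/t)^p\big)_+\le\int\big(1-(u_v/t)^p\big)_+\le|\{u_v<t\}| .
\]
Let $p\to\infty$ and use Fatou's lemma.
\end{proof}

\end{document}
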